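\documentclass[10pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

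\begin{document}

\title[Extinction time on random regular graphs]
{The Eyring--Kramers Law for the extinction time of\\ the contact process on random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the mean extinction time of the contact process on a random $d$-regular graph with $N$ vertices up to a factor $1+o(1)$, for every fixed $d\ge3$ and every sufficiently large fixed infection rate. It is a constant times $N^{-1/2}e^{\gamma N}$, multiplied by a random factor of order one that is given by the numbers of short cycles. This identifies the limit law of the extinction time. The process has no finite-dimensional reduction on these graphs. Instead, we express the extinction rate as the partition function of an interface in space-time, and evaluate its first two moments over the graph by Laplace's method for a Gaussian field. The prefactor $N^{-1/2}$ comes from the freedom to translate the interface in time.
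\end{abstract}

\maketitle

\section{Introduction}

Harris \cite{harris} proposed the contact process as a model for an infection that confers no immunity. Each infected vertex of a graph recovers at rate $1$ and infects each neighbor at rate $\lambda$; see \cite{liggett} for background. On a finite graph $G$, the all-healthy state is absorbing and is reached almost surely. The time $\tau_G$ needed to reach it from the all-infected state is the \emph{extinction time}.

For large $\lambda$ the process is metastable, and $\tau_G$ can be studied at three levels of precision. The first is to show that it is exponentially large in the number of vertices. This is known for all connected graphs of bounded degree when $\lambda>\lambda_c(\ZZ)$ \cite{mmvy}, and $\tau_G/\EE\tau_G$ is then asymptotically exponential \cite{mmvy,sv17}. The second is to prove that $|G|^{-1}\log\tau_G$ converges. This has been done for boxes \cite{ds,mountford} and for several random graphs with a self-similar structure \cite{sv21}.

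The third level is an \emph{Eyring--Kramers law}, which gives $\EE\tau_G$ up to a factor $1+o(1)$ \cite{bdh}. On the complete graph it follows from the reduction to a birth and death chain \cite{ad}. Jo \cite{jo} proved such a law on stars, where the process reduces to a walk on a ladder, by combining an explicit stationary measure with non-reversible potential theory. As is stressed there, these reductions depend on a very large symmetry group, and little is available without one.

Random regular graphs are a standard model of a sparse homogeneous network. Mourrat and Valesin \cite{mv} and Lalley and Su \cite{ls} showed that the process survives on them for an exponential time when $\lambda$ exceeds the lower critical value of the regular tree. Schapira and Valesin \cite{sv21} list the configuration model among the cases where their method does not give the exponent. In the physics literature, extinction times on networks are estimated through mean-field or pair approximations \cite{hs,lss}.

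In this paper, we prove the Eyring--Kramers law on random $d$-regular graphs for all $d\ge3$ and all $\lambda\ge\lambda_0(d)$. The result is Theorem \ref{thm:main}. It gives the exponential factor, the power of $N$, the constant, and the dependence on the individual graph. We know of no earlier result of this precision for the contact process on expanders of bounded degree. Our argument needs $\lambda$ to be large, and does not reach the whole supercritical phase.

The method starts from a simple observation. Suppose that each vertex $x$ recovers only once, at time $h_x$. Up to the factor accounting for the absence of other recoveries, this has probability density $\exp(-\lambda\sum_{x\sim x'}|h_x-h_{x'}|)$, the weight of a solid-on-solid interface. For fixed $\lambda$, a positive fraction of the vertices are reinfected during the final collapse, so this picture is wrong by a factor exponential in $N$. We correct it by a convergent expansion. The main difficulty is that the interface has a continuous symmetry, namely translation in time. It is therefore not a perturbation of a product measure, however large $\lambda$ is, and cycles of all lengths contribute to the prefactor. We average over the graph by Wick's formula, which turns the symmetry into a manifold of saddle points that can be treated exactly.

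Several ingredients have a history. Contours for the one-dimensional contact process appear in \cite{gg,ds}. Our treatment of the interface follows Dobrushin \cite{dobrushin} and uses the cluster expansion of \cite{kp,ueltschi}. Gaussian integrals were used to average over regular graphs in \cite{bcp}. For Laplace's method along a manifold, see \cite{langer,er}. The use of operator norms that multiply under tensor products to control a second moment is in the spirit of \cite{gsv}. The last step is small subgraph conditioning \cite{rw,janson}. Limit laws of a similar form are known for the number of spanning trees \cite{gkw} and for random cluster partition functions \cite{hjp}.

\section{Model and Main Results}

Fix $d\ge3$. Let $G_N$ be a uniformly chosen simple $d$-regular graph on $N$ vertices, where $dN$ is even. Given the graph, $\PP$ and $\EE$ refer to the contact process started from the all-infected state. Thus $\EE\tau_{G_N}$ is a random variable, being a function of $G_N$. Let $X_\ell$ be the number of cycles of length $\ell$ in the graph. Put $\mu_\ell=(d-1)^\ell/(2\ell)$, and let $(\mathsf X_\ell)_{\ell\ge1}$ be independent Poisson variables with means $\mu_\ell$.

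\begin{theorem}[Eyring--Kramers law]\label{thm:main}
There is $\lambda_0=\lambda_0(d)$ such that the following holds for every $\lambda\ge\lambda_0$. There are constants $\gamma_\lambda>0$, $\kappa_\lambda>0$ and $\theta_\ell=\theta_\ell(\lambda)>1$, $\ell\ge3$, with\footnote{The letters $C,c$ denote positive constants that depend only on $d$, unless stated otherwise. We write $o_{\mathbf P}(1)$ for a function of the random graph that tends to $0$ in probability.}
\begin{equation}\label{eq:thetatail}
|(d-1)^\ell(\theta_\ell-1)-1|\le Ce^{-c\ell},
\end{equation}
such that, if $L_N\to\infty$ sufficiently slowly,
\begin{equation}\label{eq:main}
\EE\tau_{G_N}=\kappa_\lambda\,N^{-1/2}e^{\gamma_\lambda N}
\prod_{\ell=3}^{L_N}\Bigl(e^{\frac1{2\ell}}\,\theta_\ell^{-X_\ell}\Bigr)\,(1+o_{\mathbf P}(1)).
\end{equation}
Moreover, $\sqrt N e^{-\gamma_\lambda N}\tau_{G_N}$ converges in law to
\[
\kappa_\lambda\,\mathsf E\prod_{\ell\ge3}\Bigl(e^{\frac1{2\ell}}\,\theta_\ell^{-\mathsf X_\ell}\Bigr),
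\]
where $\mathsf E$ is an independent exponential variable of mean one.
\end{theorem}

By \eqref{eq:thetatail}, the logarithms of the factors have summable means and variances. So the product converges almost surely to a positive, non-constant limit. Each cycle of length $\ell$ divides the mean extinction time by $\theta_\ell$.

The constants are determined by a fixed point equation on the regular tree; see \eqref{eq:fixed} and \eqref{eq:constants}. They become explicit as $\lambda\to\infty$. With $B$ the beta function, put
\[
p=\frac2{d-2},\qquad
y_0=\frac d4\Bigl(\frac{dp}4\,B\bigl(p+1,\tfrac12\bigr)\Bigr)^{\frac{d-2}2},\qquad
\rho_j=\frac{p(p+1)}{(p+j)(p+j+1)}\quad(j\ge0).
\]
For example, $y_0=3/\sqrt{10}$ when $d=3$. Note that $\rho_0=1$ and $\rho_1=1/(d-1)$.

\begin{theorem}[Asymptotics of the constants]\label{thm:constants}
As $\lambda\to\infty$,
\[
\gamma_\lambda-\log\lambda\to\log y_0,\qquad
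\lambda\kappa_\lambda\to e^{3/4}\sqrt{\frac{2\pi(3d-2)}{d(d-1)(d-2)}},\qquad
\theta_\ell\to\sum_{j\ge0}\rho_j^\ell .
\]
\end{theorem}

We use the configuration model, in which $dN$ half-edges are paired uniformly at random. Expectation in this model is denoted by $\bE$. The counts $(X_\ell)_{\ell\ge1}$ converge to $(\mathsf X_\ell)_{\ell\ge1}$ in law and with all moments, and conditioning on $X_1=X_2=0$ gives $G_N$ \cite{bollobas80}. A union bound over vertex sets shows that the multigraph is connected with probability $1-O(1/N)$. Finally, there is $c_0=c_0(d)>0$ such that, with probability tending to one, $G_N$ satisfies
\begin{equation}\label{eq:expander}
\#\{\text{edges leaving }S\}\ge c_0|S|\qquad\text{whenever }|S|\le N/2;
\end{equation}
see \cite{bollobas88}.

From now on we rescale time, so that the infection rate is $1$ and the recovery rate is $\eps=1/\lambda$. The extinction time becomes $\tau'=\lambda\tau_G$. We fix a constant $\beta$, large in terms of $d$, and put $\delta=\beta^{-1/d}$. We then take $\eps$ small in terms of $d$ and $\beta$.

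Section \ref{sec:front} expresses $\EE\tau_G$ through a partition function $Z_G$. Section \ref{sec:gauss} writes the moments of a periodic version of $Z_G$ as Gaussian integrals. Section \ref{sec:landscape} studies the saddle points of these integrals. Section \ref{sec:proof} evaluates the integrals and proves the two theorems.

\section{The Extinction Front}\label{sec:front}

\subsection{Fronts and Holes}
Let $G$ be a finite connected $d$-regular multigraph with $N$ vertices. A \emph{history} is a family $\xi=(\xi_x)$ of right-continuous functions $\RR\to\{0,1\}$ with finitely many jumps. We require that all of them equal $1$ (infected) near $-\infty$, and that they share a common value near $+\infty$. In an integral $d\xi$, we sum over the numbers of jumps and integrate the jump times with Lebesgue measure. Simultaneous jumps may be ignored.

A \emph{wall} is a maximal time interval during which the two ends of a given edge disagree. Each wall joins two jumps, so the walls form a graph of degree at most $d$ on the set of jumps. We call $\xi$ \emph{linked} if this graph is nonempty and connected. Let $J(\xi)$ be the number of jumps and $A(\xi)$ the total length of the walls. Put
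\[
q(\xi)=\eps^{\#\text{recoveries}}\,e^{-A(\xi)}\prod_{\text{infections }(x,t)}\#\{\text{edges from $x$ to vertices infected at time }t^-\}.
\]
The law of the contact process on $[0,t]$ has density $q(\xi)\exp(-\eps\int_0^t|\xi_s|\,ds)$, where $|\xi_s|$ is the number of infected vertices.

\begin{lemma}[Peierls bound]\label{lem:peierls}
Let $0<a\le1$. The integral of $e^{-aA}$ over linked histories with $J$ jumps, one of which is placed at a given space-time point, is at most $(5^d/a)^J$.
\end{lemma}

\begin{proof}
Choose a spanning tree of the graph of walls, rooted at the given jump. For each jump and each half-edge at its vertex, record whether the corresponding wall leads to a child. If it does, record also whether the child is earlier or later, and at which end of the edge it lies. There are at most $5^{dJ}$ such records. A record and the $J-1$ wall lengths determine the jump times, with Jacobian one. Each length integrates to at most $1/a$.
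\end{proof}

A linked history is a \emph{hole} if it ends in the all-infected state, and a \emph{front} if it ends in the all-healthy state. Two histories \emph{touch} if they have healthy points at the same time at equal or adjacent vertices. Histories that do not touch can be superposed by taking the union of their healthy sets. Then $q$ is multiplicative, and $A$ and $J$ are additive.

\begin{lemma}\label{lem:decomp}
Every history with $q>0$ is, in a unique way, a superposition of pairwise non-touching linked histories. These are all holes if it ends in the all-infected state. Otherwise exactly one is a front.
\end{lemma}

\begin{proof}
Split the healthy set into its connected components in space-time. At most one is unbounded. A wall and its two ends border the same component, so it suffices to show that the jumps of each component are connected by walls. We check this by induction over the jump times, for the healthy set truncated at the current time. A recovery at $x$ merges the components of the healthy neighbors of $x$, and each of these neighbors has a wall ending at this jump. At an infection of $x$ some neighbor is infected, because $q>0$. The wall between $x$ and that neighbor ends at this jump and belongs to the component of $x$.
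\end{proof}

\subsection{Cluster Expansion}
For a hole $\eta$, let $v(\eta)=\sum_x\int(1-\eta_x)$ be its volume. Its \emph{support} is the set of vertices at which it jumps. Call $\eta$ \emph{admissible} if $c_0v(\eta)\le A(\eta)$. Under \eqref{eq:expander}, every hole whose support has at most $N/2$ vertices is admissible. On admissible holes, define $\mathfrak m(d\eta)=q(\eta)e^{\eps v(\eta)}d\eta$. Since $q\le(d\eps)^{J/2}e^{-A}$, Lemma \ref{lem:peierls} gives
\begin{equation}\label{eq:holebound}
\int\one\{\eta\text{ has a jump in }\{x\}\times[0,1]\}\,(e\beta)^{J}e^{A/2}\,d\mathfrak m\le C\eps\beta^2 .
\end{equation}

We use the following theorem \cite[Theorem 1]{ueltschi}. Let $\mathfrak m$ be a measure on holes, and let $a\ge0$ satisfy $\int e^a\,d\mathfrak m<\infty$ and
\begin{equation}\label{eq:KP}
\int\one\{\eta'\text{ touches }\eta\}\,e^{a(\eta')}\,\mathfrak m(d\eta')\le a(\eta)\qquad\text{for all }\eta.
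\end{equation}
A \emph{cluster} is a finite sequence of holes that is connected under touching. Then the partition function of non-touching families of holes is the exponential of the total mass of a signed measure $\phi$ on clusters. On sequences of length $n$, the measure $\phi$ is $\mathfrak m^{\otimes n}$ times a coefficient that depends only on which pairs touch. The clusters containing a hole from a set $\mathcal B$ have $|\phi|$-mass at most $\int_{\mathcal B}e^a\,d\mathfrak m$.

We apply this in bounded time intervals with $a=(J+A)/8$, both to $\mathfrak m$ and to $\beta^Je^{A/8}\mathfrak m$. If $\eta'$ touches $\eta$, then, at equal or adjacent vertices, a healthy interval of one of them contains the start of a healthy interval of the other. The duration of a hole is at most $A$. So \eqref{eq:holebound} bounds the left side of \eqref{eq:KP} by $C\eps\beta^2(v(\eta)+J(\eta))$, which is at most $a(\eta)$ for small $\eps$.

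Let $S(\cC)$ be the union of the supports in a cluster $\cC$, and let $t_-(\cC)$ and $t_+(\cC)$ be its first and last jump times. The measure $\phi$ is invariant under time shifts, and we obtain
\begin{equation}\label{eq:clusterbound}
\int\one\{x\in S,\ t_-\in[0,1]\}\,\beta^{|S|}e^{(t_+-t_-)/8}\,d|\phi|\le1/\beta .
\end{equation}
For a history $\xi$ and a connected vertex set $S$, define
\[
b(\cC,\xi)=\one\{\cC\text{ does not touch }\xi\}-\frac1{|S(\cC)|}\sum_{x\in S(\cC)}\xi_x(t_-(\cC)),\qquad
U_S(\xi)=\int_{S(\cC)=S}b(\cC,\xi)\,d\phi .
\]
The quantity $U_S$ depends only on the edges incident to $S$ and on the history at their ends.

Suppose that the box $S(\cC)\times[t_-,t_+]$ meets no jump of $\xi$, and no wall on an edge incident to $S(\cC)$. Then $\xi$ is constant on the box and its neighbors, so $b(\cC,\xi)=0$. By \eqref{eq:clusterbound}, the boxes that meet a given wall of length $l$ carry weight at most $C(1+l)/\beta$. Therefore
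\begin{equation}\label{eq:Ubound}
\sum_S\beta^{|S|}|U_S(\xi)|\le\int\beta^{|S(\cC)|}|b(\cC,\xi)|\,d|\phi|\le\frac C\beta(A+J)\le\frac{A+J}8 .
\end{equation}

\subsection{The Extinction Rate}
The \emph{height} of a front at $x$ is $h_x=\int(\xi_x(t)-\one_{t<0})\,dt$. It lies between the first and the last jump at $x$. Define
\[
W(\xi)=\eps^{-N}q(\xi)\exp\Bigl(\sum_SU_S(\xi)\Bigr),\qquad
Z_G=\int_{\text{fronts}}\one\{h_1\in[0,1)\}\,W(\xi)\,d\xi .
\]

\begin{proposition}[Mean extinction time formula]\label{prop:rate}
Uniformly over simple $d$-regular graphs on $N$ vertices that satisfy \eqref{eq:expander}, we have
\[
\EE\tau_G=\frac{\lambda^{N-1}}{Z_G}(1+o(1)),
\]
and $\tau_G/\EE\tau_G$ converges in law to an exponential variable of mean one.
\end{proposition}

\begin{proof}
\step{1} The free energy of the holes.

Let $e_S=\phi(S(\cC)=S,\ t_-\in[0,1])$. Take a set $S$ with $|S|\le N/2$, and keep all vertices outside $S$ permanently infected. By Lemma \ref{lem:decomp}, the partition function of holes in $S\times[0,t]$ equals $e^{\eps|S|t}$ times the probability that this process is all-infected at time $t$. That probability has a positive limit as $t\to\infty$. Hence $\sum_{S'\subseteq S}e_{S'}=\eps|S|$. M\"obius inversion and \eqref{eq:clusterbound} give
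\begin{equation}\label{eq:eS}
e_S=\eps\one\{|S|=1\}\quad\text{for }|S|\le N/2,\qquad\sum_{|S|>N/2}|e_S|\le N\beta^{-N/2}.
\end{equation}

\step{2} Extinction by time $t$, where $\beta^{N/4}\le t\le2\beta^{N/4}$.

Let $\pi(t)=\PP[\tau'\le t]$. Decompose the trajectory by Lemma \ref{lem:decomp}, and let $\xi$ be the superposition of the front and the inadmissible holes. The sum over admissible holes in $[0,\infty)$ that do not touch $\xi$ has logarithm
\[
\int_{t_-\ge0}\one\{\cC\text{ does not touch }\xi\}\,d\phi
=\int_{t_-\ge0}b(\cC,\xi)\,d\phi+\eps\int_0^t|\xi_s|\,ds+O(tN\beta^{-N/2}),
\]
by \eqref{eq:eS}. The middle term cancels the corresponding factor in the density of the process. Thus
\[
\pi(t)=(1+o(1))\int q(\xi)\exp\Bigl(\int_{t_-\ge0}b(\cC,\xi)\,d\phi\Bigr)d\xi,
\]
where all jumps of $\xi$ lie in $[0,t]$.

The exponent is at most $(A+J)/8$ in absolute value. By Lemma \ref{lem:peierls}, fronts with $h_1$ in a unit interval have total weight at most $(C\eps)^N$, even with an extra factor $e^{A/4}$. An inadmissible hole has at least $N/2$ recoveries, so these holes have total weight at most $tN(C\eps)^{N/2}$. We discard all terms with an inadmissible hole, all fronts with $A>N^2$, and all fronts with $h_1\notin[N^3,t-N^3]$. The error is at most
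\[
(C\eps)^N\bigl(t^2N(C\eps)^{N/2}+te^{-N^2/4}+N^3\bigr).
\]
In the remaining fronts, all jumps lie within $N^2$ of $h_1$. So the restriction to $[0,t]$ is void, and by \eqref{eq:clusterbound} the restriction $t_-\ge0$ changes the exponent by $o(1)$.

Fronts with one jump at each vertex, all in $[0,1)$, show that $Z_G\ge c^N$. Since $\beta$ is large and $\eps$ is small, the error above is $o(t\eps^NZ_G)$. We conclude that
\begin{equation}\label{eq:pit}
\pi(t)=(1+o(1))\,t\eps^NZ_G,\qquad\pi(t)\to0 .
\end{equation}

\step{3} Renewal.

Use the graphical construction. Call an interval of length $2$ a \emph{reset} if it has no recovery marks, every vertex is joined to vertex $1$ by an infection path in its first half, and vertex $1$ is joined to every vertex in its second half. Without recoveries, an infected set of size $m$ grows at rate at least $c_0\min(m,N-m)$. A sum of independent exponentials with rates $c_0,2c_0,\dots,nc_0$ has the law of the maximum of $n$ exponentials of rate $c_0$. Hence one infected vertex covers $G$ within time $1$ with probability at least $(1-e^{-c_0/2})^N$. By time reversal, a given interval is a reset with probability at least $e^{-CN}$.

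Put $t=\beta^{N/4}$ and $s=2N^2e^{CN}$, so that $s=o(t)$. An interval of length $s$ contains a reset with probability at least $1-e^{-N^2/2}$. Let $B_j$ be the event that the process started all-infected at time $jt-s$ is alive at time $(j+1)t$. If $B_j$ occurs and $[jt-s,jt]$ contains a reset for every $0\le j<m$, then $\tau'>mt$. The events $B_j$ are increasing. Harris' inequality and monotonicity therefore give
\[
(1-\pi(t+s))^m-me^{-N^2/2}\le\PP[\tau'>mt]\le(1-\pi(t))^m .
\]
With \eqref{eq:pit}, this shows that $\eps^NZ_G\tau'$ converges to a unit exponential variable, in law and in mean.
\end{proof}

\section{Gaussian Representation}\label{sec:gauss}

\subsection{Periodic Heights}
We now make the heights periodic, so that the translation group becomes compact. Fix $T\ge1$, put $\bS=\RR/T\ZZ$, and orient the edges of a $d$-regular multigraph $G$, which need not be connected.

Consider a pair $(\xi,n)$, where $\xi$ is a history ending in the all-healthy state and $n\in\ZZ^{E(G)}$. Across an edge $e=(x,x')$ we compare $\xi_x(t)$ with $\xi_{x'}(t-n_eT)$. Walls, $A$, $q$ and linkedness are defined through this comparison. If $A_e$ is the length of the walls on $e$, then
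\begin{equation}\label{eq:gradient}
|h_x-h_{x'}-n_eT|\le A_e .
\end{equation}
A \emph{gauge transformation} translates each $\xi_x$ by a multiple of $T$ and corrects $n$ accordingly. If some gauge transformation makes $n$ vanish on the edges incident to $S$, we define $U_S(\xi,n)$ in that gauge. Otherwise we put $U_S(\xi,n)=0$. Lemma \ref{lem:peierls} holds for each fixed $n$, and the bound \eqref{eq:Ubound} on $\sum_S\beta^{|S|}|U_S|$ still holds, with the same proofs.

Let $W(\xi,n)=\eps^{-N}q\exp(\sum_SU_S)$ if $(\xi,n)$ is linked on every component of $G$, and let $W=0$ otherwise. Define
\[
Y_G=\sum_n\int\one\{h_x\in[0,T)\text{ for all }x\}\,W(\xi,n)\,d\xi .
\]
Let $Y_G^{\rm far}$ be the same expression with the extra factor
\[
\frac1N\sum_{x,x'}\one\{\dist_{\bS}(h_x,h_{x'})>T/10\}+\sum_e\one\{A_e>T/10\}.
\]
If this factor is less than $1$, all heights lie in an arc of length $T/5$ and all $A_e\le T/10$. By \eqref{eq:gradient}, $n$ is then gauge equivalent to $0$. For connected $G$, the terms in which $n$ is gauge equivalent to $0$ add up to $TZ_G$. Since $W\ge0$, we get
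\begin{equation}\label{eq:sandwich}
0\le Y_G-TZ_G\le Y_G^{\rm far}\qquad\text{for connected }G .
\end{equation}

\subsection{Expansion into Pieces}
A \emph{piece} $P$ is a finite connected multigraph in which every vertex has $d$ half-edges, some of which may be unpaired. We call these \emph{loose}, and write $|P|$ for the number of vertices. Define $W$ on $P$ as above, with two restrictions: a vertex with a loose half-edge has exactly one jump, and it belongs to no set $S$.

Expand $\exp(\sum_SU_S)=\sum_{\mathcal S}\prod_{S\in\mathcal S}(e^{U_S}-1)$. In each term, call a vertex \emph{active} if it has more than one jump or lies in a set of $\mathcal S$. For $F\subseteq E(P)$, keep the terms in which $F$ is the set of edges incident to active vertices. Summing and integrating these terms at given heights defines a signed measure $\omega_{P,F}$ on $\bS^{V(P)}$. It is invariant under a common translation of the heights. For a single vertex without edges, it is Lebesgue measure. Put
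\[
K(h)=\sum_{n\in\ZZ}e^{-|h+nT|}.
\]

\begin{lemma}\label{lem:pieces}
Regard the components $Q$ of $(V(P),F)$ as pieces. Then
\begin{equation}\label{eq:factor}
\omega_{P,F}=\prod_Q\omega_{Q,E(Q)}\prod_{xx'\in E(P)\setminus F}K(h_x-h_{x'}).
\end{equation}
The total variation of $\omega_{P,F}$ is at most $TC^{|P|}\delta^{|F|}$. This bound remains true if all terms are replaced by their absolute values and multiplied by $e^{A/8}$.
\end{lemma}

\begin{proof}
Both ends of an edge $e\notin F$ have one jump. Such an edge enters the weight only through $e^{-A_e}$, and the sum over $n_e$ gives $K$. So for \eqref{eq:factor} we only need to show that the history is linked on $P$ if and only if it is linked on every $Q$.

The `if' part is clear. Conversely, suppose that $Q\ne P$, so that $Q$ has a vertex with a single jump. Consider a component of the graph of walls on $Q$. The walls on an edge pair up its jumps at the two ends. Hence its number of jumps has the same parity at all vertices of $Q$. It follows that one component contains the jumps of all single-jump vertices. Any other component would meet no edge outside $F$, and so would also be a component on $P$.

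For the bound, note that there are at least $|F|/d$ active vertices. We may therefore extract the factor $\delta^{|F|}$ at the price of a factor $\beta$ for each active vertex. Since $1+\beta^{|S|}|e^{U_S}-1|\le\exp(\beta^{|S|}|U_S|)$, the sum over $\mathcal S$ is then at most $e^{(A+J)/8}$, by \eqref{eq:Ubound}. Including $e^{A/8}$, the integrand is at most
\[
\delta^{|F|}(d\eps\beta)^{(J-|P|)/2}e^{J/8}e^{-3A/4}.
\]
By \eqref{eq:gradient} we have $|n_e|\le1+A_e$, so $e^{-A/4}\le C^{|P|}\prod_ee^{-|n_e|/4}$, which is summable over $n$. Apply Lemma \ref{lem:peierls} to the remaining factor $e^{-A/2}$, and sum over $J\ge|P|$. The common translation gives the factor $T$.
\end{proof}

To treat $Y_G^k$ for $k\in\{1,2\}$, we take heights in $\bS^k$ and write $K$ also for $K^{\otimes k}$. For a set $D\subseteq E(P)$ of \emph{forced} edges, put
\[
w_P^D=\sum_{F_1\cup\dots\cup F_k\cup D=E(P)}\ \bigotimes_{i=1}^k\omega_{P,F_i},\qquad w_P=w_P^\emptyset .
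\]
Given a function $\psi_\alpha$ on $\bS^k$ for each loose half-edge $\alpha$, let $w_P^D[(\psi_\alpha)]$ be the integral of the product of these functions, each evaluated at the height of its vertex. We write $w_P^D[\psi]$ if all of them equal $\psi$. Each marginal of $|w_P^D|$ is a multiple of Lebesgue measure, so Lemma \ref{lem:pieces} gives
\begin{equation}\label{eq:wbound}
|w_P^D[(\psi_\alpha)]|\le T^kC^{|P|}\delta^{|E(P)\setminus D|}\prod_\alpha\|\psi_\alpha\|_\infty .
\end{equation}
Here the factor $T^k$ can be dropped if one supremum norm is replaced by an $L^1$ norm, or two are replaced by $L^2$ norms.

\subsection{Wick's Formula}
Let $g$ be the centered Gaussian field on $\bS^k$ with covariance $K$, and let $\rE$ denote its expectation. Its Cameron--Martin space $\cH$ is the $k$-fold tensor power of the space with squared norm $\frac12\int_{\bS}(\psi^2+\psi'^2)$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $\cH$, and put $\|\psi\|_*=\|\psi\|_2+\|\psi\|_\infty$. Then $\|\psi\|_*\le C\|\psi\|$ and $\rE\|g\|_*\le CT$.

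Expand $Y_G^k$ by \eqref{eq:factor}, group the vertices into the components of $F_1\cup\dots\cup F_k$, and sum over $G$. The loose half-edges of these pieces are then paired in all possible ways, with a factor $K$ for each pair. By Wick's formula, this sum is $\rE\prod_Pw_P[g]$. The exponential formula and a rescaling give
\begin{equation}\label{eq:wick}
\bE Y_G^k=\Gamma_N\,\rE\,\cQ\bigl(g/\sqrt{dN}\bigr),\qquad
\Gamma_N=\frac{N!\,(dN)^{dN/2}}{N^N(dN-1)!!}=\sqrt{\pi N}\,e^{(d/2-1)N}(1+O(N^{-1})),
\end{equation}
where $\cQ(\psi)$ is the coefficient of $y^N$ in $e^{\mathcal F(y,\psi)}$, and
\[
\mathcal F(y,\psi)=\sum_{m\ge1}\frac{y^m}{m!}\sum_{P\text{ on }\{1,\dots,m\}}\frac{N^m}{(dN)^{|E(P)|}}\,w_P[\psi].
\]
Half-edges are labelled in this sum. The function $\cQ$ is translation invariant. It is even, because $dN$ is even.

A piece with $r=|E(P)|-|P|+1$ independent cycles carries the factor $N^{1-r}$. Accordingly, we write
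\[
\mathcal F=N\cT+\cU+N^{-1}\mathcal R,
\]
where $\cT$ contains the trees, $\cU$ the unicyclic pieces, and $\mathcal R$ the rest. In $\mathcal R$ we keep only $m\le N$, which does not change $\cQ$.

For a piece $B$, let $\widehat B$ be the infinite $d$-regular graph obtained by growing a tree, called a \emph{branch}, from each loose half-edge. Let $o$ denote a single vertex and $C_\ell$ a cycle of length $\ell$. Sums over $P\supseteq B$ run over finite connected subgraphs of $\widehat B$ that contain $B$. Counting labellings gives
\begin{equation}\label{eq:TU}
\cT(y,\psi)=\sum_{P\ni o}\frac{y^{|P|}}{|P|}w_P[\psi],\qquad
\cU(y,\psi)=\sum_{\ell\ge1}\mu_\ell\sum_{P\supseteq C_\ell}y^{|P|}w_P[\psi].
\end{equation}
We also define the \emph{dressed weight} of $B$ by
\[
[B]=\sum_{P\supseteq B}y^{|P|}w_P^{E(B)}[\psi].
\]
Thus $[o]=y\partial_y\cT$. The factor $1/|P|$ in \eqref{eq:TU} allows us to move the root $o$ to any distinguished vertex of $P$. We call this \emph{rerooting}.

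There are at most $m!\,C^m(dm)^{2r}/r!$ pieces with $m$ vertices and $r$ independent cycles. For $m\le N$ we have $\sum_{r\ge2}N^{2-r}(dm)^{2r}/r!\le C^m$. A tree has at least $d$ loose half-edges, and a unicyclic piece has at least one. Hence \eqref{eq:wbound} yields the following. If $|y|\le R$, $\|\psi\|_*\le R$, and $\delta$ is small in terms of $R$, then
\begin{equation}\label{eq:TUR}
\cT=y\int\psi^d+O_R(\delta),\qquad|\cU|\le C_R(1+\|\psi\|_1),\qquad|\mathcal R|\le C_RT^k .
\end{equation}
The first estimate also holds for derivatives of order at most three in $(y,\psi)$, taken with respect to $\|\cdot\|_*$. We shall use only a value of $R$ that depends on $d$ alone.

\section{Energy Landscape}\label{sec:landscape}

In this section $T$ is large, and $o_\star(1)$ denotes a quantity that tends to $0$ as $\delta\to0$ and $T\to\infty$. We write $\psi^s=\psi(\cdot-s)$.

\subsection{The Limiting Problem}
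On $\RR$, let $\varphi_0$ be the positive multiple of $\sech^p(h/p)$ with $\frac12\int(\varphi_0^2+\varphi_0'^2)=1$. Direct computation gives
\[
\varphi_0-\varphi_0''=2y_0\varphi_0^{d-1},\qquad y_0\int\varphi_0^d=1 .
\]
Let $\bar\varphi$ be the $k$-fold tensor power of the periodization of $\varphi_0$. Define
\[
\Phi_0(\psi)=1+\log\Bigl|\int\psi^d\Bigr|-\frac d2\|\psi\|^2,\qquad
\Phi_0^*=1-\frac d2-k\log y_0,\qquad
M_0\psi=(d-1)y_0^k\,K*(\bar\varphi^{d-2}\psi).
\]

\begin{lemma}\label{lem:limit}
\begin{enumerate}
\item For every $r>0$ there is $r'>0$ such that, for large $T$, we have $\Phi_0(\psi)\le\Phi_0^*-r'$ unless $\psi$ is within $\cH$-distance $r$ of a translate of $\pm\bar\varphi$.
\item As $T\to\infty$, the eigenvalues of $M_0$ on $\cH$ converge to the numbers $(d-1)\rho_{j_1}\cdots\rho_{j_k}$. The largest is $d-1$, with asymptotic eigenvector $\bar\varphi$. The next is $1$, of multiplicity $k$, with asymptotic eigenvectors $\partial_i\bar\varphi$. All others are at most $1-c$.
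\end{enumerate}
\end{lemma}

\begin{proof}
On $\RR$, the sharp Sobolev inequality is $\int|\psi|^d\le y_0^{-1}\|\psi\|^d$, with equality only for multiples of translates of $\varphi_0$ \cite{nagy}. On $\RR^2$, put $f(h)=\|\psi(h,\cdot)\|$. Then $|f'|\le\|\partial_1\psi(h,\cdot)\|$, and so
\[
\int|\psi|^d\le y_0^{-1}\int f^d\le y_0^{-2}\|f\|^d\le y_0^{-2}\|\psi\|^d .
\]
Equality forces $f$ to be optimal and $\psi(h,\cdot)/f(h)$ to be independent of $h$. So the optimizers are multiples of translates of $\varphi_0\otimes\varphi_0$. On $\bS$, we can cut the circle at a point where $\psi^2\le2\|\psi\|^2/T$ and extend $\psi$ by exponential tails. Hence the same inequalities hold on $\bS^k$ up to a factor $1+o(1)$.

Now take a sequence with $T\to\infty$ and $\Phi_0(\psi)\ge\Phi_0^*-o(1)$. Then $\|\psi\|\to1$ and $\int|\psi|^d\to y_0^{-k}$, so $\|\psi\|_\infty\ge c$. Bounded sets of $\cH$ are equicontinuous. After translations, a subsequence therefore converges locally uniformly to a nonzero limit, whose squared norm we call $a$. Both $\|\psi\|^2$ and $\int|\psi|^d$ split, up to $o(1)$, between the limit and the remainder. The Sobolev inequality gives $1\le a^{d/2}+(1-a)^{d/2}$, so $a=1$. Thus the convergence holds in norm and the limit is an optimizer. This proves (1).

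For (2), it suffices to take $k=1$. The nonzero spectrum of $M_0$ is that of $(d-1)y_0V^{1/2}KV^{1/2}$ on $L^2$, where $V=\bar\varphi^{d-2}$. This kernel converges in Hilbert--Schmidt norm to its analogue on $\RR$. In the variable $h/p$, the equation for an eigenvalue $(d-1)\rho$ on $\RR$ is
\[
-\psi''+p^2\psi=\rho^{-1}p(p+1)\sech^2\cdot\,\psi .
\]
This is the P\"oschl--Teller equation. It has a square integrable solution, unique up to a scalar, exactly when $\rho=\rho_j$ for some $j$. The first two solutions are $\varphi_0$ and $\varphi_0'$.
\end{proof}

\subsection{The Saddle Point}
Let $\psi$ be within a small fixed $\|\cdot\|_*$-distance of a translate of $\bar\varphi$. By \eqref{eq:TUR}, the equation $y\partial_y\cT=1$ has a unique root $y(\psi)>0$ near $1/\int\psi^d$. At this root, put
\[
\Psi(\psi)=\cT-\log y,\qquad\sigma^2=(y\partial_y)^2\cT=1+O(\delta),\qquad\Phi(\psi)=\Psi(\psi)-\frac d2\|\psi\|^2 .
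\]
Then $\Psi=1+\log\int\psi^d+O(\delta)$, together with its derivatives of order at most three.

Let $\zeta_i(\psi)=\langle\psi,\partial_i\bar\varphi\rangle$ and $\zeta=(\zeta_1,\dots,\zeta_k)$. Each $\zeta_i$ is integration against a smooth function, each derivative of which is bounded in $L^1$ uniformly in $T$.

\begin{proposition}\label{prop:saddle}
There is $r_0=r_0(d)>0$ such that $\Phi$ has exactly one critical point $\varphi$ with $\zeta(\varphi)=0$ and $\|\varphi-\bar\varphi\|\le r_0$. It satisfies $\|\varphi-\bar\varphi\|=o_\star(1)$. Let $\cO$ be the set of its translates and let $y=y(\varphi)$.
\begin{enumerate}
\item We have $\Phi(\psi)\le\Phi(\varphi)-c\dist_\cH(\psi,\cO)^2$ whenever $\dist_\cH(\psi,\cO)\le2r_0$.
\item The functions $\partial_i\varphi$ belong to $\cH$, satisfy $\|\partial_i\varphi-\partial_i\bar\varphi\|=o_\star(1)$, and span the kernel of $\Phi''(\varphi)$. On its orthogonal complement, $\Phi''(\varphi)\le-c$.
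\item Fix a half-edge $\alpha$ at $o$. Then $\Phi(\varphi)=1-\frac d2-\log y$, and
\begin{equation}\label{eq:fixed}
[o]=1,\qquad\varphi(h)=\sum_{P\ni o:\ \alpha\text{ loose}}y^{|P|}\,w_P[K(h-\cdot)\text{ at }\alpha,\ \varphi\text{ elsewhere}].
\end{equation}
\item We have $\|\varphi\|_1\le C$. For $k=1$, we have $|\varphi(h)|\le Ce^{-c|h|}$ on $[-T/2,T/2]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\Phi'(\bar\varphi)=o_\star(1)$ and $\Phi''(\bar\varphi)=-d(1-M_0+d\,\bar\varphi\otimes\bar\varphi)+o_\star(1)$. By Lemma \ref{lem:limit}(2), $\Phi$ is uniformly strictly concave on the slice $\{\zeta=0\}$ in a fixed ball around $\bar\varphi$. It therefore has a unique critical point on the slice there, which is a maximum at distance $o_\star(1)$ from $\bar\varphi$. By the inverse function theorem for $s\mapsto\zeta(\psi^s)$, every $\psi$ near $\bar\varphi$ has a translate on the slice that is still near $\bar\varphi$. Since $\Phi$ is translation invariant, this maximum is a critical point in $\cH$, and (1) follows.

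Both $\varphi$ and $\varphi^s$ are critical. Hence $\varphi^s-\varphi$ is annihilated by the average of $\Phi''$ along the segment between them. For small $s$, this average is uniformly negative on the slice, so
\[
\|\varphi^s-\varphi\|\le C|\zeta(\varphi^s-\varphi)|\le C|s|.
\]
Thus $\partial_i\varphi\in\cH$, and these functions lie in the kernel of $\Phi''(\varphi)$. Also $\zeta(\partial_i\varphi)=\zeta(\partial_i\bar\varphi)+o_\star(1)$. The rest of (2) follows by perturbation from Lemma \ref{lem:limit}(2).

The critical point equations are $y\partial_y\cT=1$ and $\cT'=d\langle\varphi,\cdot\rangle$, where the prime denotes the derivative in $\psi$. Testing against $K(h-\cdot)$ and rerooting gives \eqref{eq:fixed}. A tree with $m$ vertices has $(d-2)m+2$ loose half-edges, so
\begin{equation}\label{eq:euler}
\cT'(y,\psi)[\psi]=(d-2)\,y\partial_y\cT+2\cT .
\end{equation}
At the critical point this reads $d\|\varphi\|^2=d-2+2\cT$, which gives the value of $\Phi(\varphi)$.

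Each term of \eqref{eq:fixed} has at least two factors $\varphi$. By \eqref{eq:wbound}, $\varphi$ is the convolution of $K$ with a measure of bounded total variation, so $\|\varphi\|_1\le C$. Let $k=1$ and $m(r)=\sup_{r\le|h|\le T/2}|\varphi(h)|$. Suppose that $|h|\ge r$ in \eqref{eq:fixed}. Then the argument of $K$ exceeds $r/4$, or $A>r/4$, or all heights in $P$ are at distance at least $r/2$ from $0$. Lemma \ref{lem:pieces} gives $m(r)\le Cm(r/2)^2+Ce^{-cr}$. As $\varphi$ is uniformly close to $\bar\varphi$, the value $m(r)$ is small for a large fixed $r$. Iteration gives exponential decay.
\end{proof}

\subsection{Cycle Weights}
From now on, $\cT$, $\cU$, $\sigma^2$ and the dressed weights are evaluated at $(y,\varphi)$ unless other arguments are shown. Put $\theta_\ell=[C_\ell]$.

For loose half-edges $\alpha\ne\alpha'$ of a tree, let $m(\alpha,\alpha')$ be the number of vertices on the path between them. For $|u|\le2$, define a symmetric operator $M(u)$ on $\cH$ by
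\[
\langle\psi,M(u)\psi'\rangle=\frac1d\sum_{P\ni o}\frac{y^{|P|}}{|P|}\sum_{\alpha\ne\alpha'}u^{m(\alpha,\alpha')}\,w_P[\psi\text{ at }\alpha,\ \psi'\text{ at }\alpha',\ \varphi\text{ elsewhere}].
\]
Then $\cT''=dM$, where $M=M(1)$. At least one factor $\varphi$ remains in each term, and $\|\varphi\|_1\le C$. So this bilinear form is given by a measure of bounded total variation on pairs of heights. Since $\|K(h-\cdot)\|\le C$, the trace norm of $M(u)$ is bounded. In trace norm,
\begin{equation}\label{eq:M1}
M(u)=uM_1+O(\delta),\qquad M_1\psi=(d-1)y\,K*(\varphi^{d-2}\psi),
\end{equation}
and $M_1=M_0+o_\star(1)$ in operator norm. Define the $k\times k$ matrices
\[
\mathsf G_{ij}=\langle\partial_i\varphi,\partial_j\varphi\rangle,\qquad
\Lambda_{ij}=\langle\partial_i\varphi,\tfrac{dM}{du}(1)\,\partial_j\varphi\rangle .
\]
Let $\det'$ denote the Fredholm determinant on the orthogonal complement of the $\partial_i\varphi$.

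\begin{proposition}[Fluctuation determinant]\label{prop:det}
We have $\Lambda=\mathsf G+O(\delta)$ and
\begin{equation}\label{eq:thetak}
|(d-1)^\ell(\theta_\ell-1)-k|\le Ce^{-c\ell}.
\end{equation}
Moreover, with $\cE=\exp\bigl(-\sum_{\ell\ge1}\ell^{-1}\{(d-1)^\ell(\theta_\ell-1)-k\}\bigr)$,
\begin{equation}\label{eq:det}
e^{-2\cU}\,\sigma^2\,\frac{\det'(1-\Psi''(\varphi)/d)}{\det\mathsf G}=\frac{2\,\cE}{\det\Lambda}.
\end{equation}
\end{proposition}

\begin{proof}
\step{1} Elimination of $y$.

Let $\chi\in\cH$ represent $y\partial_y\cT'$. Then $\Psi''=dM-\sigma^{-2}\chi\otimes\chi$. Translation invariance gives $\langle\chi,\partial_i\varphi\rangle=0$, so $M\partial_i\varphi=\partial_i\varphi$. By \eqref{eq:M1} and Lemma \ref{lem:limit}(2), these vectors span the kernel of $1-M$. Also $\Lambda=\mathsf G+O(\delta)$. Differentiating \eqref{eq:euler} in $\psi$ and in $y$ gives
\[
d(M-1)\varphi=(d-2)\chi,\qquad\langle\chi,\varphi\rangle=(d-2)\sigma^2+2 .
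\]
The formula for a rank one perturbation now yields
\begin{equation}\label{eq:rankone}
\sigma^2\det{}'(1-\Psi''/d)=\det{}'(1-M)\Bigl(\sigma^2+\frac{\langle\chi,(1-M)^{-1}\chi\rangle}d\Bigr)=-\frac2{d-2}\det{}'(1-M).
\end{equation}

\step{2} Expansion in cycles.

Let $\cU(u)$ be the series for $\cU$ in \eqref{eq:TU}, with an extra factor $u^\ell$. It is bounded on $|u|\le2$. By rerooting, $M(u)=\sum_{j\ge1}((d-1)u)^jM^{(j)}$, where $M^{(j)}$ is the sum over trees that contain a fixed path of $j$ vertices, with $\alpha,\alpha'$ fixed at its ends.

Sort the terms of $\theta_\ell$ by the number $m$ of cycle edges that lie in none of the $F_i$. The terms with $m=0$ are those that occur in $\cU$. By \eqref{eq:factor}, the terms with a given $m\ge1$ add up to
\[
\frac\ell m\sum_{j_1+\dots+j_m=\ell}\tr\bigl(M^{(j_1)}\cdots M^{(j_m)}\bigr).
\]
Hence, for small $u$,
\begin{equation}\label{eq:zeta}
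e^{-2\cU(u)}\det(1-M(u))=\exp\Bigl(-\sum_{\ell\ge1}\frac{(d-1)^\ell\theta_\ell}\ell u^\ell\Bigr).
\end{equation}

\step{3} Zeros.

In a tree we have $\sum_{\alpha'\neq\alpha}(d-1)^{-m(\alpha,\alpha')}=1$ for every $\alpha$. Therefore $M(\frac1{d-1})\varphi=\varphi$, and the left side of \eqref{eq:zeta} vanishes at $u=\frac1{d-1}$. At $u=1$, a Schur complement on the kernel of $1-M$ gives
\begin{equation}\label{eq:atone}
\det(1-M(u))=(1-u)^k\det{}'(1-M)\frac{\det\Lambda}{\det\mathsf G}\,(1+O(1-u)).
\end{equation}
By Lemma \ref{lem:limit}(2), there is $r=r(d)\in(1,2)$ such that $\det(1-uM_1)$ has $k+1$ zeros in $|u|<r$ and has modulus at least $c$ on $|u|=r$. By \eqref{eq:M1} and Rouch\'e's theorem, $\det(1-M(u))$ has no zeros in $|u|\le r$ other than the $k+1$ just found.

Divide \eqref{eq:zeta} by $(1-(d-1)u)(1-u)^k$. The quotient is analytic, zero-free and bounded by $C$ on $|u|\le r$, and it equals $1$ at $u=0$. Its logarithm is
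\[
-\sum_{\ell\ge1}\ell^{-1}\{(d-1)^\ell(\theta_\ell-1)-k\}u^\ell .
\]
The Borel--Carath\'eodory inequality gives \eqref{eq:thetak}. The value of the quotient at $u=1$ is then $\cE$. Comparing with \eqref{eq:atone} and \eqref{eq:rankone} gives \eqref{eq:det}.
\end{proof}

\subsection{Two Replicas}
Let $y,\varphi,\theta_\ell,\Lambda,\cE$ refer to $k=1$, and use a tilde for $k=2$.

\begin{proposition}\label{prop:two}
We have $\tilde y=y^2$, $\tilde\varphi=\varphi\otimes\varphi$, $\tilde\theta_\ell=\theta_\ell^2$ and $\tilde\Lambda=\Lambda\,\mathrm{Id}$. Consequently,
\[
\tilde\cE=\cE^2\exp\Bigl(-2\sum_{\ell\ge1}\mu_\ell(\theta_\ell-1)^2\Bigr).
\]
\end{proposition}

\begin{proof}
We first show that for every piece $B$ with a loose half-edge, the two-replica dressed weight at $(y^2,\varphi\otimes\varphi)$ equals $[B]^2$. For $P_0\supseteq B$ and $F_0\subseteq E(P_0)$, put
\[
\nu(P_0,F_0)=\sum_{P\supseteq P_0}y^{|P|}\,\omega_{P,\,F_0\cup(E(P)\setminus E(P_0))}[\varphi].
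\]
Suppose that $P_1$ is $P_0$ with one more edge $e$. The terms with $e\in E(P)$ add up to $\nu(P_1,F_0\cup\{e\})$. By \eqref{eq:factor} and \eqref{eq:fixed}, the others add up to $\nu(P_1,F_0)$.

Thus $\nu$ is a finitely additive signed measure on subsets $F$ of $E(\widehat B)$, where $\nu(P_0,F_0)$ is the mass of the cylinder $\{F\cap E(P_0)=F_0\}$. Its total mass is $[B]$. If we require in addition that $F$ contains no edge leaving $P_0$, the mass is $y^{|P_0|}\omega_{P_0,F_0}[\varphi]$.

Under $\nu\otimes\nu$, explore the component of $B$ in $E(B)\cup F_1\cup F_2$ one edge at a time. Stop if $m$ new vertices have been found. The completed explorations give the two-replica series, truncated at $m$ new vertices. By Lemma \ref{lem:pieces}, the stopped ones have total mass $O((C\delta)^m)$, with a constant depending on $B$ and $T$. Letting $m\to\infty$ proves the claim.

The same argument shows that the two-replica weight is the product of the two one-replica weights in two more general situations. We may use a different translate of $\varphi$ in each branch and each replica. We may also replace a branch by a fixed function of product form.

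Taking $B=o$, we see that $(y^2,\varphi\otimes\varphi)$ solves \eqref{eq:fixed} for $k=2$. It lies on the slice and is close to $\bar\varphi$, so by uniqueness it is $(\tilde y,\tilde\varphi)$. Taking $B=C_\ell$ gives $\tilde\theta_\ell=\theta_\ell^2$, and hence the formula for $\tilde\cE$.

Finally, let $V(s,s')$ be the dressed weight of $o$ with $\varphi^s$ in the first branch and $\varphi^{s'}$ in the second. Differentiating $M(u)$ at $u=1$ distinguishes a vertex on the path from $\alpha$ to $\alpha'$. Rerooting at this vertex gives
\[
\Lambda_{ij}=(d-1)\,\partial_{s_i}\partial_{s'_j}V(0,0).
\]
We have shown that $\tilde V(s,s')=V(s_1,s_1')V(s_2,s_2')$, and $V(0,0)=1$. The first derivatives of $V$ vanish at $(0,0)$. Indeed, the $d$ branches are symmetric, and translating all of them together changes nothing. Hence $\tilde\Lambda=\Lambda\,\mathrm{Id}$.
\end{proof}

\section{Proof of the Eyring--Kramers Law}\label{sec:proof}

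\subsection{Moment Estimate}
We write $(X)_j=X(X-1)\cdots(X-j+1)$.

\begin{theorem}[Moment estimate]\label{thm:moments}
Uniformly for $\log^2N\le T\le\log^4N$, and for $k\in\{1,2\}$,
\begin{equation}\label{eq:moments}
\bE Y_G^k=y^{-N}\Bigl(\frac{dNT^2}{2\pi}\Bigr)^{k/2}\sqrt{\frac{\det\Lambda}{\cE}}\;\bigl(1+O(N^{-1/6})\bigr),
\end{equation}
where $y$, $\Lambda$ and $\cE$ are those of the $k$-replica problem. For $k=1$ and fixed $j_1,\dots,j_L$,
\begin{equation}\label{eq:insert}
\frac{\bE[Y_G\prod_\ell(X_\ell)_{j_\ell}]}{\bE Y_G}=\prod_\ell(\mu_\ell\theta_\ell)^{j_\ell}+O(N^{-1/6}),\qquad
\frac{\bE Y_G^{\rm far}}{\bE Y_G}=O(N^{-1/6}).
\end{equation}
The implied constants may depend on $\lambda$ and on the $j_\ell$.
\end{theorem}

\begin{proof}
Write $\psi=g/\sqrt{dN}$.

\step{1} Coefficient extraction.

We apply Cauchy's formula on three circles. Take first $|y|=(1+\|\psi\|_*)^{-d}$. Then $|\mathcal F|\le CN$ by \eqref{eq:wbound}, so for all $\psi$,
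\begin{equation}\label{eq:Q1}
|\cQ(\psi)|\le C^N(1+\|\psi\|_*)^{dN}.
\end{equation}
If $\|\psi\|_*\le R$, take $|y|^{-1}=\max(|\int\psi^d|,1/R)$. By \eqref{eq:TUR},
\begin{equation}\label{eq:Q2}
N^{-1}\log|\cQ(\psi)|\le1+\log\max\Bigl(\Bigl|\int\psi^d\Bigr|,\frac1R\Bigr)+C_R\delta+o(1).
\end{equation}
In the domain of $\Psi$, take $|y|=y(\psi)$. The even function $t\mapsto\operatorname{Re}\cT(y(\psi)e^{it},\psi)$ is $C^2$-close to $\cos t$. So it lies below its value at $0$ by at least $ct^2$ on $[-\pi,\pi]$. This gives $|\cQ(\psi)|\le e^{N\Psi(\psi)+CT^k}$.

If moreover $\|\psi-\varphi\|_*\le CN^{-1/5}$, then $\|\psi\|_1\le C$. The ordinary saddle point method then gives
\begin{equation}\label{eq:Q3}
\cQ(\psi)=(2\pi N\sigma^2)^{-1/2}e^{N\Psi(\psi)+\cU}\bigl(1+O(TN^{-1/5})\bigr),
\end{equation}
with $\sigma^2$ and $\cU$ evaluated at the saddle point.

\step{2} Localization.

Borell's inequality states that if a set has Gaussian measure at least $1/2$, then its enlargement by the Cameron--Martin ball of radius $r$ has measure at least $1-e^{-r^2/2}$ \cite[Section 4.3]{bogachev}. Apply it to $\{\|g\|_*\le CT\}$. We obtain a decomposition $\psi=f+f'$ with
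\[
\|f'\|_*\le CT/\sqrt N,\qquad\operatorname{Prob}(\|f\|>r)\le e^{-dNr^2/2}.
\]
In particular, $\rE[e^{dN\|f\|^2/2};\,\|f\|\le R']\le1+dNR'^2$ for every $R'$.

By \eqref{eq:Q1}, we can choose $R'=R'(d)$ so that the event $\|f\|>R'$ contributes at most $e^{N(\Phi_0^*-1)}$ to $\rE|\cQ|$. Next choose $R=R(d)$ so large that $\|\psi\|_*\le R$ on the complement and $1-\log R\le\Phi_0^*-1$.

Suppose that $f$ is at $\cH$-distance more than $r_0$ from all translates of $\pm\bar\varphi$. Then \eqref{eq:Q2} and Lemma \ref{lem:limit}(1) give
\[
|\cQ(\psi)|\le e^{dN\|f\|^2/2}\,e^{N(\Phi_0^*-c)}.
\]
Recall that $\Phi(\varphi)=\Phi_0^*+o_\star(1)$. For the remaining $f$, Step 1 and Proposition \ref{prop:saddle}(1) give
\[
|\cQ(\psi)|\le e^{dN\|f\|^2/2}\exp\bigl(N\Phi(\varphi)-cN\dist_\cH(f,\pm\cO)^2+CT\sqrt N\bigr).
\]
Let $\mathcal N$ be the set of $\psi$ within $\|\cdot\|_*$-distance $N^{-1/5}$ of $\cO$. These bounds show that
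\begin{equation}\label{eq:outside}
\rE\bigl[|\cQ(\psi)|;\ \psi\notin\mathcal N\cup(-\mathcal N)\bigr]\le e^{N\Phi(\varphi)-cN^{3/5}}.
\end{equation}
The sets $\mathcal N$ and $-\mathcal N$ are disjoint and contribute equally.

\step{3} Fixing the translation.

Let $\mathfrak n$ be the standard Gaussian density on $\RR^k$, and let $\mathsf L=(\zeta_i(\partial_j\varphi))_{i,j}$. For a large constant $C_1$, put
\[
I(\psi)=\one\{\|\psi-\varphi\|_*\le C_1N^{-1/5}\}\;\mathfrak n\bigl(\sqrt{dN}\,\zeta(\psi)\bigr).
\]
Suppose that $\|\psi-\varphi\|_*\le N^{-1/5}$. The indicator in $I(\psi^s)$ equals $1$ for $|s|\le cC_1N^{-1/5}$, and vanishes unless $s$ is small. For small $s$, the map $s\mapsto\zeta(\psi^s)$ has derivative $-\mathsf L+O(N^{-1/5}+|s|)$, and it has a zero with $|s|\le CN^{-1/5}$. A change of variables gives, for all $\psi\in\mathcal N$,
\[
\int_{\bS^k}I(\psi^s)\,ds=(dN)^{-k/2}|\det\mathsf L|^{-1}\bigl(1+O(N^{-1/5})\bigr).
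\]
Outside $\mathcal N$ this integral is at most $T^k$, and it vanishes on $-\mathcal N$. Both $\cQ$ and the law of $g$ are translation invariant, and $\cQ>0$ on $\mathcal N$. Hence, up to a polynomial multiple of the bound in \eqref{eq:outside},
\begin{equation}\label{eq:FP}
\rE\,\cQ(\psi)=2T^k(dN)^{k/2}|\det\mathsf L|\;\rE[\cQ(\psi)I(\psi)]\,\bigl(1+O(N^{-1/5})\bigr).
\end{equation}

\step{4} The Gaussian integral.

Apply the Cameron--Martin shift, after which $\psi=\varphi+g/\sqrt{dN}$. Insert \eqref{eq:Q3} and expand $\Psi$ around $\varphi$. The linear terms cancel because $\varphi$ is critical. Up to a factor $1+O(TN^{-1/5})$, the expectation $\rE[\cQ I]$ equals
\[
\frac{e^{N\Phi(\varphi)+\cU}}{(2\pi N\sigma^2)^{1/2}(2\pi)^{k/2}}\;
\rE\Bigl[\exp\Bigl(\frac{\Psi''[g,g]}{2d}-\frac{|\zeta(g)|^2}2+O(N^{-1/5}\|g\|_*^2)\Bigr);\ \|g\|_*\le C_1\sqrt d\,N^{3/10}\Bigr].
\]
By Proposition \ref{prop:saddle}(2), the operator $1-\Psi''/d+\zeta^*\zeta$ is bounded below by $c$. It differs from the identity by a trace class operator. The quadratic terms therefore define a tilted Gaussian law whose covariance is at most $C$ times the original one.

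Under this law, Anderson's inequality and Fernique's theorem \cite{bogachev} show that $\exp(c\|g\|_*^2/T^2)$ has bounded expectation. So the remainder and the cutoff change the result by a factor $1+O(T^2N^{-1/5})$. The normalizing constant of the tilted law is
\[
\det(1-\Psi''/d+\zeta^*\zeta)^{-1/2}=\Bigl(\det{}'(1-\Psi''/d)\,\frac{(\det\mathsf L)^2}{\det\mathsf G}\Bigr)^{-1/2},
\]
by a Schur complement on the span of the $\partial_i\varphi$. We combine this with \eqref{eq:wick}, \eqref{eq:FP} and $\Phi(\varphi)=1-\frac d2-\log y$, and obtain
\[
\bE Y_G^k=y^{-N}\Bigl(\frac{dNT^2}{2\pi}\Bigr)^{k/2}
\Bigl(\frac{2e^{2\cU}\det\mathsf G}{\sigma^2\det'(1-\Psi''/d)}\Bigr)^{1/2}\bigl(1+O(N^{-1/6})\bigr).
\]
Now \eqref{eq:moments} follows from \eqref{eq:det}.

\step{5} Insertions.

Let $k=1$. To count a marked cycle or edge, we force its edges to lie inside a piece. The pieces that carry marks are then distinguished from the others. So \eqref{eq:wick} holds for the numerators in \eqref{eq:insert}, with $e^{\mathcal F}$ replaced by $H(y,\psi)e^{\mathcal F}$, where $H$ is the sum over the marked pieces. The function $H$ is translation invariant, and it is at most polynomial in $N$ on each circle of Step 1. Thus Steps 2 and 3 apply, and it remains to estimate $H$ when $I(\psi)\ne0$.

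A piece whose only cycle is a marked $\ell$-cycle contributes $\mu_\ell[C_\ell]$, evaluated at $(y,\psi)$. Every other piece carrying marked cycles has at least two independent cycles, and these pieces contribute $O(T/N)$ in total. The first claim in \eqref{eq:insert} follows.

For $Y_G^{\rm far}$, consider first a marked edge, or two marked vertices in the same piece. By \eqref{eq:gradient}, the piece has $A>T/10$. By Lemma \ref{lem:pieces}, such terms contribute $N^{O(1)}e^{-cT}$, which is negligible.

Now suppose that the two marked vertices lie in different pieces. One of them has height at distance more than $T/20$ from $0$. Up to a negligible error, its piece has $A\le T/40$, so all heights in it are at distance more than $T/40$ from $0$. There, by Proposition \ref{prop:saddle}(4) and with $g$ as in Step 4,
\[
|\psi|\le a:=C(1+\|g\|_*)/\sqrt N .
\]
Trees have at least three loose half-edges, and unicyclic pieces have at least one. So this piece contributes at most $CT(Na^3+a+N^{-1})$. The other piece contributes $O(N)$, which cancels the factor $1/N$ in the definition of $Y_G^{\rm far}$. Hence $|H|\le CT(1+\|g\|_*)^3N^{-1/2}$. Under the tilted law of Step 4 this has mean $O(T^4N^{-1/2})$, and the second claim follows.
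\end{proof}

\subsection{Proof of the Main Theorems}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:constants}]
Let $k=1$, and show the dependence on $T$ by a subscript. Put $Z_G=0$ if $G$ is disconnected.

\step{1} Removing the period.

Theorem \ref{thm:moments} and Proposition \ref{prop:two} give
\begin{equation}\label{eq:second}
\frac{\bE Y_G^2}{(\bE Y_G)^2}=\exp\Bigl(\sum_{\ell\ge1}\mu_\ell(\theta_{\ell,T}-1)^2\Bigr)\bigl(1+O(N^{-1/6})\bigr).
\end{equation}
This is bounded, by \eqref{eq:thetak}. Put $\Delta=Y_G-TZ_G$, so that $0\le\Delta\le Y_G$. On connected graphs we use \eqref{eq:sandwich} and \eqref{eq:insert}. On disconnected graphs we use \eqref{eq:second} and the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{eq:Delta}
\bE\Delta=O(N^{-1/6})\,\bE Y_G .
\end{equation}
Interpolating with the second moment and applying H\"older's inequality, we also get $\bE[X_\ell\Delta]=O(N^{-c})\,\bE Y_G$.

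Put $b_T=(d\Lambda_T/(2\pi\cE_T))^{1/2}$, which lies between $c$ and $C$. For $\log^2N\le T\le\log^4N$, we have shown that
\begin{equation}\label{eq:consistent}
\bE Z_G=b_T\sqrt N\,y_T^{-N}(1+O(N^{-c})),\qquad
\frac{\bE[X_\ell Z_G]}{\bE Z_G}=\mu_\ell\theta_{\ell,T}+O(N^{-c}).
\end{equation}
The left sides do not depend on $T$. Let $T'\in[T,2T]$. Taking for $N$ the largest even integer below $e^{\sqrt T}$ gives $|\log y_T-\log y_{T'}|=O(e^{-\sqrt T})$. Summing over dyadic scales, $y_T$ has a limit $y_\infty$, with error $O(e^{-\sqrt T})$.

Next take $N$ of order $\exp(T^{1/3})$. Then $b_T-b_{T'}$ and $\theta_{\ell,T}-\theta_{\ell,T'}$ are $O(\exp(-cT^{1/3}))$, so $b_T$ and $\theta_{\ell,T}$ converge as well. Denote the limit of $\theta_{\ell,T}$ by $\theta_\ell$. By \eqref{eq:thetak}, it satisfies \eqref{eq:thetatail}, and $\cE_T$ converges. Therefore $\Lambda_T$ has a limit $\Lambda_\infty>0$. We define
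\begin{equation}\label{eq:constants}
\gamma_\lambda=\log(\lambda y_\infty),\qquad
\kappa_\lambda=\frac{e^{3/4}}\lambda\sqrt{\frac{2\pi}{d\Lambda_\infty}} .
\end{equation}
From now on $T=\log^3N$, so that $(y_T/y_\infty)^N\to1$.

\step{2} The constants for large $\lambda$.

The objects just defined do not depend on $\beta$, and we may let $\beta\to\infty$ as $\lambda\to\infty$. By Propositions \ref{prop:saddle} and \ref{prop:det}, $y_\infty\to y_0$ and
\[
\Lambda_\infty\to\|\varphi_0'\|^2=(d-1)y_0\int\varphi_0^d\tanh^2(h/p)\,dh=\frac{d-1}{2p+3}=\frac{(d-1)(d-2)}{3d-2}.
\]
For fixed $\ell\ge3$ we have $\theta_{\ell,T}=(d-1)^{-\ell}\tr M_1^\ell+O_\ell(\delta)$. The trace norm of $M_1$ is bounded, so Lemma \ref{lem:limit}(2) gives $\theta_\ell\to\sum_j\rho_j^\ell$. This proves Theorem \ref{thm:constants}.

These limits exceed $1$, and the constants in \eqref{eq:thetatail} do not depend on $\lambda$. So, after increasing $\lambda_0$, we have $\theta_\ell>1$ for all $\ell\ge3$, and $\gamma_\lambda>0$.

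\step{3} Conditioning on cycles.

The product
\[
\mathsf W=\prod_{\ell\ge1}\theta_\ell^{\mathsf X_\ell}e^{-\mu_\ell(\theta_\ell-1)}
\]
converges in $L^2$, and its second moment is $\exp\sum_\ell\mu_\ell(\theta_\ell-1)^2$. The mean of $\mathsf W\prod_\ell(\mathsf X_\ell)_{j_\ell}$ is $\prod_\ell(\mu_\ell\theta_\ell)^{j_\ell}$. Let $f$ be a polynomial in finitely many variables. By \eqref{eq:insert} and \eqref{eq:second},
\[
\bE\Bigl[\Bigl(\frac{Y_G}{\bE Y_G}-f(X)\Bigr)^2\Bigr]\longrightarrow\|\mathsf W-f(\mathsf X)\|_{L^2}^2 .
\]
Polynomials are dense in $L^2$ of the law of $\mathsf X$. Hence $(Y_G/\bE Y_G,X)$ converges in law to $(\mathsf W,\mathsf X)$. By \eqref{eq:Delta}, the same is true with $Z_G/\bE Z_G$ in place of $Y_G/\bE Y_G$.

Now condition on $X_1=X_2=0$. This event has positive limiting probability, and $\mathsf W>0$ almost surely on the corresponding limit event. Recall that
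\[
\lim_{T\to\infty}\cE_T^{-1/2}=\exp\sum_{\ell\ge1}\Bigl(\mu_\ell(\theta_\ell-1)-\frac1{2\ell}\Bigr).
\]
Therefore, if $L_N\to\infty$ slowly enough, \eqref{eq:consistent} gives
\[
Z_{G_N}=y_\infty^{-N}\sqrt{\frac{dN\Lambda_\infty}{2\pi}}\;e^{-3/4}\prod_{\ell=3}^{L_N}\Bigl(e^{-\frac1{2\ell}}\theta_\ell^{X_\ell}\Bigr)\,(1+o_{\mathbf P}(1)).
\]
The graph $G_N$ satisfies \eqref{eq:expander} with probability tending to one. Proposition \ref{prop:rate} now gives \eqref{eq:main}. The exponential limit in that proposition is uniform over such graphs, so it is asymptotically independent of $G_N$. This gives the limit law of $\tau_{G_N}$.
\end{proof}

\begin{remark}
The assumption that $\lambda$ is large is used twice. It makes the expansions of Sections \ref{sec:front} and \ref{sec:gauss} converge, and it keeps the saddle point close to the explicit profile $\varphi_0$. We expect \eqref{eq:main} to hold for all $\lambda$ above the lower critical value of the $d$-regular tree, but we do not prove this. The averaging in Section \ref{sec:gauss} relies on the randomness of the graph, and gives no corresponding result for tori.
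\end{remark}

\end{document}
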